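# Convex dynamics can compute: undecidability of probabilistic testing and of multi-objective stochastic games

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wang and Larsen asked in 1992 for complete axiomatisations of the probabilistic may- and must-testing preorders. Deng, van Glabbeek, Hennessy and Morgan found them for recursion-free processes. We prove that no effective axiomatisation exists for finite-state processes. The preorders are not recursively enumerable, even when one process has no probabilistic choice and the other is a fixed three-state process with one fair coin.

The proof rests on a general theorem: it is undecidable whether a fixed convex polytope, read as a transition relation, has an infinite run from a given initial polytope. This theorem also settles three other problems, each by undecidability: achievability in multi-objective stochastic games, distributional safety of Markov decision processes, and termination of single-path linear-constraint loops from given initial states.

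## 1. Introduction

### Testing

Wang and Larsen [21] extended may- and must-testing to processes with both probabilistic and nondeterministic choice. They asked for alternative characterisations and complete axiomatisations of the resulting preorders. Both were obtained in [8] for a recursion-free probabilistic CSP, with recursion left as future work. The characterisations, by simulation and failure simulation, were extended to finite-state processes in [9]. To my knowledge, axiomatisability and decidability for finite-state processes have remained unsettled.

There were grounds to expect positive answers. Classical testing is decidable on finite-state processes [7], and probabilistic bisimilarities have complete finite-state axiomatisations [10, 12]. Decidability of probabilistic simulation equivalence is even asserted in passing in [17].

Let $I$ be the process

$$I \;=\; a.I \;\Box\; b.(b.0 \oplus_{1/2} 0).$$

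**Theorem 1.** The following problems are $\Pi^0_1$-hard. The input is a finite labelled transition system $S$ over $\{a,b\}$, without probabilities or silent moves.

1. Is $I\sqsubseteq_{\rm may}S$? Is $S\,\Box\, I$ may-equivalent to $S$?
2. Is $S\sqsubseteq_{\rm must}I$? Is $S\,\Box\, I$ must-equivalent to $S$?
3. Is there a simulation from $I$ to $S$? Is there a failure simulation?

Consequently, no proof system with a recursively enumerable set of theorems is sound and complete for may- or must-testing of finite-state processes with rational probabilities. This holds both for the preorders and for the equivalences.

Simulation here is Segala's probabilistic forward simulation, which coincides with trace distribution precongruence [16]. So that precongruence is undecidable too.

The closest earlier negative results concern emptiness of probabilistic automata [19] and trace refinement of labelled Markov decision processes [11]. Their hardness comes from arbitrary products of several stochastic matrices. Such products offer a route to undecidability for two unrestricted probabilistic processes. In Theorem 1, however, $S$ has no probabilities and $I$ has a single loop. We use a different mechanism, which has wider consequences.

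### The general theorem

All polytopes and polyhedra below are closed, convex and rational. Let $R\subseteq[0,1]^d\times[0,1]^d$ and $Y\subseteq[0,1]^d$ be polytopes. Call $(Y,R)$ **viable** if there is an infinite sequence with $y_0\in Y$ and $(y_t,y_{t+1})\in R$ for all $t\ge0$.

**Theorem 2.** There are a fixed $d$ and a fixed polytope $R$ for which deciding viability of $(Y,R)$, given $Y$, is $\Pi^0_1$-complete.

### Three further consequences

**Stochastic games.** The input is a finite turn-based stochastic game, with target sets $T_j$ and rational thresholds $\theta_j$. The *achievability problem* asks whether Max has a strategy that, against every strategy of Min, reaches each $T_j$ with probability at least $\theta_j$. Strategies may use memory and randomisation.

Chen et al. [6] proved PSPACE-hardness, and undecidability of the variant with deterministic strategies. Brenguier and Forejt [5] proved decidability for two objectives in *stopping* games, those that end almost surely under all strategies. Ashok et al. [2] gave an approximation algorithm and called decidability the main open question. It is still listed as open in [13].

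**Theorem 3.** Achievability is undecidable. This holds for stopping games with a fixed number of targets, in which Max moves only once and Min only decides when to stop.

**Distributional safety.** Given a Markov decision process (MDP), an initial distribution and a polytope of distributions, is there a strategy that keeps the state distribution in the polytope forever? Akshay, Genest and Vyas [1] decided the variants in which the initial distribution is quantified existentially or universally. For a given initial distribution they recorded Skolem-hardness.

**Theorem 4.** Distributional safety from a given initial distribution is undecidable. This holds when every action is deterministic and the only constraint is that a given set of states has probability at least $1/2$.

**Linear-constraint loops.** A *single-path linear-constraint loop* is a conjunction of rational linear inequalities between the current and next values of its variables. Over $\mathbb Z$, Ben-Amram, Genaim and Masud [3] obtained lower bounds for termination under a precondition by simulating Petri nets. They proved undecidability when an irrational coefficient is allowed, and left the rational case open; see also the survey [4]. Karimov, Ouaknine and Worrell [15] recently proved that termination from *all* real initial states is decidable.

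**Theorem 5.** There is a fixed single-path linear-constraint loop whose termination from a given polyhedron of initial states is undecidable over each of $\mathbb Z$, $\mathbb Q$ and $\mathbb R$. Over $\mathbb R$, termination of a given loop from a single rational state is also undecidable.

### The idea

The common obstacle is convexity. The average of two runs is a run, and a function with a convex graph is affine. So a convex relation cannot directly implement a zero test.

We write a counter machine as an iteration $x\mapsto\max(0,Ax)$ and relax this to $x'\ge0$, $x'\ge Ax$. If $A$ is small, the true computation is the unique cheapest relaxed run. We do not know its cost. The system therefore also guesses a solution of the dual linear program, one step at a time, and pays for its run out of the dual value. A run that deviates even once eventually exhausts this budget.

Simulating machines by piecewise-linear maps is classical; see Siegelmann and Sontag [20]. Representing such maps as optimisers of linear programs is also known [14], and primal–dual certificates are standard. The new step is that a fixed finite-dimensional convex relation can generate and check the certificate of an entire infinite computation.

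## 2. Proof of Theorem 2

Vector inequalities and $x^+=\max(0,x)$ are understood coordinatewise.

### Counter machines

By Minsky [18], there is a two-counter machine for which

$$H=\{N\in\mathbb N:\text{the machine halts when started with counters }(N,0)\}$$

is $\Sigma^0_1$-complete. Fix such a machine, with initial state $q_0$ and halting state $h$. We may assume that it empties both counters before entering $h$.

Each state $q\ne h$ has a counter $i(q)$, an increment $\delta(q)\in\{1,-1\}$, and successors $\mathrm{zero}(q)$ and $\mathrm{pos}(q)$. The machine takes the first successor if the value $c$ of counter $i(q)$ is zero, and the second otherwise. It then replaces $c$ by $(c+\delta(q))^+$.

**Lemma 6.** There are an integer $n\times n$ matrix $B$, a coordinate $*$, and vectors $\xi_0\in\mathbb N^n$ computable from $N$, with $\|\xi_0\|_1=N+1$, such that the orbit $\xi_{t+1}=(B\xi_t)^+$ has the following properties.

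- If $N\notin H$, then $\xi_t\ne0$ and $\xi_t(*)=0$ for all $t$.
- If $N\in H$, then $\xi_t(*)=1$ for some $t$, and $\xi_t=0$ for all large $t$.

*Proof.* Use coordinates $c_1,c_2,s$, a coordinate $u_q$ for each state $q$, and a coordinate $v_q$ for each $q\ne h$. Define linear forms

$$\pi_q=[q=q_0]\,s+\sum_{p\ne h:\ \mathrm{zero}(p)=q}v_p+\sum_{p\ne h:\ \mathrm{pos}(p)=q}(u_p-v_p).$$

The matrix $B$ is given by the update

$$s'=0,\qquad u_q'=\pi_q^+,\qquad v_q'=(\pi_q-c_{i(q)})^+,\qquad c_i'=\Big(c_i+\sum_{q\ne h:\ i(q)=i}\delta(q)\pi_q\Big)^+.$$

In $\xi_0$, set $s=1$, $c_1=N$, and all other coordinates to zero. Let $*$ be $u_h$.

We claim that, up to the halting time, $c_1,c_2$ are the counter values at time $t$, and $(\pi_q)_q$ is the indicator vector of the current state. This holds initially. Suppose the current state is $q\ne h$. Then $u_q'=1$, and $v_q'$ indicates whether the tested counter is zero. All other $u'$ and $v'$ coordinates vanish. Hence the new forms $\pi$ indicate the correct successor, and the counters are updated correctly.

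If the configuration at time $t$ is $(h,0,0)$, then $\xi_{t+1}$ is the unit vector at $u_h$, and $\xi_{t+2}=0$. Both assertions follow. ∎

### Enforcing a nonlinear orbit by linear constraints

Let $e=(\tfrac12,\dots,\tfrac12)\in\mathbb R^n$.

**Lemma 7.** Let $A$ be an $n\times n$ matrix whose columns have $\ell_1$-norm at most $1/4$. Fix $x_0\in\mathbb R^n$. Consider the following linear system in the unknowns $x_{t+1}\in\mathbb R^n$, $\lambda_t\in[0,1]^n$ and $r_t\in\mathbb R$, for $t\ge0$:

$$
\begin{aligned}
&\text{(C0)}&& r_0=\lambda_0\cdot Ax_0,\\
&\text{(C1)}&& x_{t+1}\ge Ax_t,\qquad x_{t+1}\ge0,\\
&\text{(C2)}&& \lambda_t\le e+A^{\mathsf T}\lambda_{t+1},\\
&\text{(C3)}&& r_{t+1}=r_t-e\cdot x_{t+1},\qquad r_{t+1}\ge0.
\end{aligned}
$$

(a) Every solution satisfies $x_{t+1}=(Ax_t)^+$ for all $t$.

(b) There is a solution with $0\le r_t\le\|x_0\|_1$ for all $t$. If $A$ and $x_0$ are rational and the orbit in (a) is eventually zero, this solution is rational and eventually zero.

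*Proof.* The hypothesis gives $\|Ax\|_1\le\|x\|_1/4$ and $\|A^{\mathsf T}\lambda\|_\infty\le\|\lambda\|_\infty/4$. In particular,

$$e+A^{\mathsf T}\lambda\in[\tfrac14,\tfrac34]^n\qquad\text{for all }\lambda\in[0,1]^n. \tag{1}$$

Define the slacks

$$w_t=x_{t+1}-Ax_t,\qquad \mu_t=e+A^{\mathsf T}\lambda_{t+1}-\lambda_t.$$

Expanding these definitions gives the identity

$$e\cdot x_{t+1}+\lambda_{t+1}\cdot Ax_{t+1}-\lambda_t\cdot Ax_t\;=\;\mu_t\cdot x_{t+1}+\lambda_t\cdot w_t. \tag{2}$$

(a) Put $g_t=r_t-\lambda_t\cdot Ax_t$. By (C0), $g_0=0$. By (C1)–(C3) and (2),

$$g_t-g_{t+1}=\mu_t\cdot x_{t+1}+\lambda_t\cdot w_t\ge0.$$

By (C3), $\sum_{t\ge1}e\cdot x_t\le r_0$. These vectors $x_t$ are nonnegative, so $x_t\to0$. Since $\lambda_t$ is bounded and $r_t\ge0$ for $t\ge1$, we get $\liminf g_t\ge0$. A nonincreasing sequence that starts at $0$ and has nonnegative lower limit is identically zero. Therefore, for all $t$ and $i$,

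$$\mu_t(i)\,x_{t+1}(i)=\lambda_t(i)\,w_t(i)=0.$$

By (1), $\mu_t(i)+\lambda_t(i)\ge1/4$. So $x_{t+1}(i)=0$ or $w_t(i)=0$. Together with (C1), this says that $x_{t+1}=(Ax_t)^+$.

(b) Let $x_{t+1}=(Ax_t)^+$. Let $D_t$ be the diagonal matrix whose $i$-th diagonal entry is $1$ if $(Ax_t)(i)>0$, and $0$ otherwise. By (1), the map

$$(\lambda_t)_t\longmapsto\big(D_t(e+A^{\mathsf T}\lambda_{t+1})\big)_t$$

sends $([0,1]^n)^{\mathbb N}$ into itself. It is a $1/4$-contraction in the supremum norm, so it has a fixed point $(\lambda_t)_t$. By (1), this fixed point satisfies (C2).

In a coordinate where $D_t$ is $1$, both $\mu_t$ and $w_t$ vanish. Where $D_t$ is $0$, both $\lambda_t$ and $x_{t+1}$ vanish. So the right side of (2) is zero. Set

$$r_t=\lambda_t\cdot Ax_t=\lambda_t\cdot x_{t+1}.$$

Then $0\le r_t\le\|x_{t+1}\|_1\le\|x_0\|_1$. Condition (C0) holds by definition, and (2) gives (C3).

If the orbit is eventually zero, so are $D_t$, $\lambda_t$ and $r_t$. The remaining $\lambda_t$ are obtained by a finite backward recursion, which preserves rationality. ∎

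**Proof of Theorem 2.** Fix a positive integer $\gamma$ such that $A=B/\gamma$ satisfies the hypothesis of Lemma 7. Let $d=2n+1$ and write $y=(x,\lambda,r)\in[0,1]^d$.

Define $R$ by the one-step constraints (C1)–(C3) and the equation $x(*)=0$. It does not depend on $N$. Put $x_0=\xi_0/(N+1)$ and

$$Y_N=\{(x,\lambda,r)\in[0,1]^d:\ x=x_0,\ \ r=\lambda\cdot Ax_0\}.$$

This is a polytope because $x_0$ is a constant. Both $R$ and $Y_N$ are nonempty.

By Lemma 7(a), every infinite run from $Y_N$ has $x_t=\gamma^{-t}\xi_t/(N+1)$. The constraint $x_t(*)=0$ then forces $N\notin H$. Conversely, if $N\notin H$, the solution in Lemma 7(b) stays in the unit cube and is an infinite run. Thus

$$(Y_N,R)\text{ is viable}\iff N\notin H. \tag{3}$$

For membership in $\Pi^0_1$, compactness shows that an infinite run exists exactly when runs of every finite length exist. For each length this is a rational linear program. ∎

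## 3. Balanced random walks

A *graph* here is a finite directed graph with a nonempty set of initial vertices, in which every vertex has a successor. A *random walk* is a random infinite path $X_0,X_1,\dots$ that starts at an initial vertex. Its law is arbitrary.

**Proposition 8.** From $(Y,R)$ one can compute a graph $G$, with some vertices coloured red, such that the following are equivalent.

- (i) $(Y,R)$ is viable.
- (ii) Some random walk has $\Pr[X_t\text{ is red}]=1/2$ for all $t$.
- (iii) Some random walk has $\Pr[X_t\text{ is red}]\ge1/2$ for all $t$.
- (iv) Some random walk has $\Pr[X_t\text{ is red}]\le1/2$ for all $t$.

*Proof.* First replace each defining inequality $\ell\ge0$ of $Y$ or $R$ by an equation $\ell=cs$. Here $s\in[0,1]$ is a new coordinate of the current state, and $c$ is a positive integer bounding $\ell$ on the cube. This preserves viability. After clearing denominators, $Y$ and $R$ are cut out of unit cubes by affine equations $f_j(y)=0$ and $g_j(y,y')=0$ with integer coefficients. We keep writing $d$ for the dimension.

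*Step 1: vectors become expectations.* Take the graph on

$$W=\{0,1\}^d\times\{0,1\}^d\times\{0,1\}$$

with edges $(u,u',\iota)\to(u',u'',0)$. The initial vertices are those with $\iota=1$. Let $\Phi$ consist of the integer-valued functions $\iota f_j(u)$ and $g_j(u,u')$ on $W$.

A random walk $(Z_t)$ on $W$ is just a random sequence of bit vectors $u_t$. The means $y_t=\mathbb E u_t$ can form any sequence in $[0,1]^d$, and affine functions commute with expectation. So (i) holds exactly when some random walk satisfies

$$\mathbb E\,\varphi(Z_t)=0\qquad\text{for all }\varphi\in\Phi\text{ and all }t. \tag{4}$$

*Step 2: expectations become events of probability one half.* Choose an integer $M\ge1$ that bounds every $|\varphi|$. Let $U=W\times\{1,\dots,2M\}$, with edges and initial vertices determined by the $W$-component alone. Let $\mathcal E$ consist of the following subsets of $U$ and their complements:

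- $L=W\times\{1,\dots,M\}$;
- $(L\setminus\{(w,i)\})\cup\{(w,j)\}$, for $w\in W$ and $i\le M<j$;
- $E_\varphi=\{(w,j):j\le M+\varphi(w)\}$, for $\varphi\in\Phi$.

A distribution $\nu$ on $U$ gives probability $1/2$ to all sets of the first two kinds exactly when $\nu(w,j)$ does not depend on $j$. Indeed, comparing a set of the second kind with $L$ gives $\nu(w,i)=\nu(w,j)$ whenever $i\le M<j$, and the converse is immediate. For such $\nu$,

$$\nu(E_\varphi)=\frac12+\frac{\mathbb E_\nu\varphi}{2M}.$$

Any random walk on $W$ lifts to $U$ by choosing the second components uniformly and independently. Thus (4) is achievable exactly when some random walk on $U$ gives every set in $\mathcal E$ probability $1/2$ at every time.

*Step 3: check the events in turn.* List $\mathcal E$ as $E_0,\dots,E_{m-1}$. The graph $G$ has vertices $(z,k)\in U\times\{0,\dots,m-1\}$. Its edges are $(z,k)\to(z,k+1)$ for $k<m-1$, and $(z,m-1)\to(z',0)$ for each edge $z\to z'$ of $U$. Its initial vertices are the $(z,0)$ with $z$ initial. Colour $(z,k)$ red if $z\in E_k$.

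Random walks on $G$ correspond to random walks $(Z_t)$ on $U$, and

$$\Pr[X_{mt+k}\text{ is red}]=\Pr[Z_t\in E_k].$$

This proves (i)⇔(ii). Since $\mathcal E$ is closed under complement, (iii) and (iv) are each equivalent to (ii). ∎

**Proof of Theorem 4.** Add two vertices to $G$, one red and one not, each with edges to all initial vertices. Start in the uniform distribution on these two. Regard the graph as an MDP whose actions choose an outgoing edge, and require the red vertices to have probability at least $1/2$.

Every strategy induces a random walk. Conversely, the time-dependent strategy with kernels $\Pr[X_{t+1}=v'\mid X_t=v]$ reproduces the one-time marginals of any random walk. So a safe strategy exists exactly when (iii) holds. Now apply Theorem 2. ∎

## 4. Probabilistic testing

### Definitions

A probabilistic labelled transition system has transitions $s\xrightarrow{\alpha}\Delta$ from states to distributions. The label $\alpha$ is a visible action or the silent action $\tau$. A *test* is such a system with some states marked successful. We write $\omega$ for a successful state.

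In the composition of a test $T$ with a process $P$, silent moves interleave and visible actions synchronise. A synchronisation leads to the product of the two target distributions. A *scheduler* chooses an available transition whenever there is one, and may use the history and randomisation. Let $\mathcal A(T,P)$ be the set of probabilities of reaching success, over all schedulers. Then:

- $P\sqsubseteq_{\rm may}Q$ if, for all $T$, each element of $\mathcal A(T,P)$ is at most some element of $\mathcal A(T,Q)$.
- $P\sqsubseteq_{\rm must}Q$ if, for all $T$, each element of $\mathcal A(T,Q)$ is at least some element of $\mathcal A(T,P)$.

These are the preorders of [8, 9]. For recursion-free processes and tests, randomisation only takes convex hulls of the outcome sets of [8], which does not affect the comparisons.

We need simulations only for systems without $\tau$. Write $\bar s$ for the point distribution at $s$. Transitions lift to distributions by convex combination: $\sum p_i\bar s_i\xrightarrow{\alpha}\sum p_i\Delta_i$ if $s_i\xrightarrow{\alpha}\Delta_i$ for all $i$. The states $s_i$ need not be distinct.

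A *simulation* is a relation $\lhd$ from states to distributions with the following property. If $s\lhd\Theta$ and $s\xrightarrow{\alpha}\Delta$, then one can write $\Delta=\sum p_i\bar s_i$ so that $\Theta\xrightarrow{\alpha}\sum p_i\Theta_i$ with $s_i\lhd\Theta_i$. It is a *failure simulation* if, in addition, $s\lhd\Theta$ implies that every action disabled at $s$ is disabled throughout the support of $\Theta$. It goes *from $I$ to $S$* if $I\lhd\bar S$.

### The reduction

Take the graph $G$ of Proposition 8. Let $O_v=b.0$ if $v$ is red, and $O_v=0$ otherwise. Define

$$S_v=\Big(\mathop{\Box}_{v\to v'}a.S_{v'}\Big)\ \Box\ b.O_v,
\qquad
S=\Big(\mathop{\Box}_{v\text{ initial}}a.S_v\Big)\ \Box\ b.b.0\ \Box\ b.0.$$

Each summand contributes one transition. So $S$ is a finite transition system without probabilities or silent moves. The states $I$, $S$, $S\,\Box\,I$ and $S_v$ all enable exactly $a$ and $b$.

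**Lemma 9.** If $(Y,R)$ is viable, then for every test $T$,

$$\mathcal A(T,I)\subseteq\mathcal A(T,S)=\mathcal A(T,S\,\Box\,I).$$

Moreover, there is a failure simulation from $I$ to $S$.

*Proof.* Let $(X_t)$ be a walk satisfying (ii), and let $\sigma$ be a scheduler for $T$ composed with $I$. We construct a scheduler for $T$ composed with $S$.

It privately samples the walk. It then follows $\sigma$ on the *erased history*, in which $S$ and every $S_v$ are replaced by $I$. It always uses the transition of the test that $\sigma$ chooses. For the process it acts as follows.

- At the $(t+1)$-st synchronisation on $a$, it moves to $S_{X_t}$.
- At the first synchronisation on $b$, it uses the unique $b$-transition of the current $S_{X_t}$. If no $a$ has occurred, it chooses uniformly between the two $b$-transitions of $S$.

After that $b$, the process is in $b.0$ or $0$, and the scheduler follows $\sigma$ unchanged. The private sampling can be replaced by history-dependent randomisation, by conditioning on the history. Since the enabled actions agree, this scheduler stops only when no transition is available.

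Until the first $b$, the erased history is independent of the walk. Conditional on that history, the $b$-step therefore leads to $b.0$ with probability $1/2$, independently of the test's move. This is exactly what happens in $I$. So the whole erased history has the same law as under $\sigma$, which proves the inclusion.

For $S\,\Box\,I$, follow the given scheduler unchanged if the first transition of the process comes from $S$. Use the construction above if it comes from $I$. This gives $\mathcal A(T,S\,\Box\,I)\subseteq\mathcal A(T,S)$. The reverse inclusion holds because $S\,\Box\,I$ has every transition of $S$ and enables the same actions.

Finally, let $\Theta_t$ be the law of $S_{X_t}$. Then

$$\bar S\xrightarrow{a}\Theta_0\xrightarrow{a}\Theta_1\xrightarrow{a}\cdots,$$

and each of these distributions has a $b$-transition to $\frac12\overline{b.0}+\frac12\bar0$. Relate $I$ to all of them, and relate $b.0$ and $0$ to their own point distributions. This is a failure simulation. ∎

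**Lemma 10.** If $(Y,R)$ is not viable, there are recursion-free tests $T,T'$ with rational probabilities such that

$$\mathcal A(T,I)=\mathcal A(T',I)=\{\tfrac12\},
\qquad
\max\mathcal A(T,S)<\tfrac12<\min\mathcal A(T',S).$$

Both tests have $1/2$ as an outcome on $S\,\Box\,I$. Moreover, there is no simulation from $I$ to $S$.

*Proof.* Let $C_k\subseteq[0,1]^k$ be the set of vectors $(\Pr[X_t\text{ is red}])_{t<k}$ of random walks. It is the convex hull of the colour vectors of the paths $v_0\cdots v_{k-1}$ with $v_0$ initial.

The laws of random walks form a weakly compact set, and each inequality in (iii) is a closed condition. Since (iii) fails, some $C_k$ is disjoint from $[\frac12,\infty)^k$. By separation of rational polyhedra, there are rational weights $p_t\ge0$ with sum $1$ such that

$$p\cdot z<\tfrac12\qquad\text{for all }z\in C_k.$$

Discard trailing zero weights, so that $p_{k-1}>0$. Put $q_t=p_t/(p_t+\dots+p_{k-1})$ and define

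$$T=a.T_0,\qquad T_t=b.b.\omega\ \oplus_{q_t}\ a.T_{t+1}\quad(t<k-1),\qquad T_{k-1}=b.b.\omega.$$

Branches of probability zero are omitted. With probability $p_t$, this test performs $t+1$ actions $a$ and then tries $bb$. On $I$ it succeeds with probability $1/2$. The same outcome is available on $S\,\Box\,I$.

On $S$, the scheduler must choose $v_t$ as part of the $(t+1)$-st synchronisation, before the coin in $T_t$ is resolved. A deterministic scheduler is therefore just a path $v_0\cdots v_{k-1}$. Its outcome is $\sum_t p_t[v_t\text{ is red}]$. Hence

$$\mathcal A(T,S)=\{p\cdot z:z\in C_k\},$$

whose maximum is below $1/2$. The test $T'$ is obtained in the same way from the failure of (iv).

Suppose now that $\lhd$ is a simulation with $I\lhd\bar S$. Let $\mathcal C$ be the convex hull of $\{\Theta:I\lhd\Theta\}$. Each member of $\mathcal C$ has an $a$-successor in $\mathcal C$. It also has a $b$-successor in which at least half the mass enables $b$.

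So there is a sequence $\bar S\xrightarrow{a}\Theta_0\xrightarrow{a}\Theta_1\xrightarrow{a}\cdots$ in which every $\Theta_t$ gives mass at least $1/2$ to the states $S_v$ with $v$ red. The lifted transitions supply the kernels of a random walk with these marginals. That walk satisfies (iii), a contradiction. ∎

**Proof of Theorem 1.** Apply the construction to $(Y_N,R)$. By Lemmas 9 and 10 and by (3), each of the six questions has answer yes exactly when $N\notin H$. The complement of $H$ is $\Pi^0_1$-complete, so it is not recursively enumerable. A sound and complete proof system with recursively enumerable theorems would enumerate it. ∎

**Remarks.**

1. The conclusion covers decidable axiom schemata, finitary rules such as fixed-point induction, and auxiliary operators. It does not exclude rules with infinitely many premises.
2. The theorem holds for every class of tests that contains the recursion-free rational ones. Lemma 9 preserves the law of the whole run of the test, so the theorem also holds for action-based and vector-based testing.
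3. In [9], unfolding a recursion takes a silent step. Inserting one deterministic $\tau$-step before each of $I$, $S$, $S\,\Box\,I$ and $S_v$ leaves both arguments about test outcomes unchanged. So the testing results also hold under that convention.

## 5. Multi-objective stochastic games

**Proof of Theorem 3.** Take $(Y,R)=(Y_N,R)$. Define five nonempty polytopes in $[-4,4]^{2d}$:

$$
\begin{aligned}
J&=\{(-2y,-y'):y\in Y,\ y'\in[0,1]^d\},\\
K_0&=\{(2y,y'):(y,y')\in R\},&\qquad L_0&=[-4,4]^d\times\{0\},\\
K_1&=\{(y',2y):(y,y')\in R\},& L_1&=\{0\}\times[-4,4]^d.
\end{aligned}
$$

*The game.* For each of these polytopes $Z$ there is a position $[Z]$, at which Max chooses a vertex $z$ of $Z$. Chance then moves to one of $4d$ terminals $(i,\pm)$, where $1\le i\le2d$. The terminal $(i,\pm)$ has probability

$$\frac{1\pm z_i/4}{4d}.$$

There are also two positions $m_0,m_1$ of Min. The game starts with a fair coin that leads to $[J]$ or to $m_0$. At $m_i$, Min either *stops*, which leads to $[K_i]$, or *continues*. If Min continues, a fair coin leads to $[L_i]$ or to $m_{1-i}$.

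The game is stopping, and Max moves once in every terminating play. Her objective is to reach each terminal with probability at least $1/(4d)$. This is equivalent to requiring that the vector $z$ she chooses has expectation zero.

*Strategies.* Call the $(t+1)$-st visit to a position of Min *stage $t$*. Only one history leads to stage $t$. As far as expectations are concerned, a strategy of Max is therefore an arbitrary choice of points

$$j\in J,\qquad k_t\in K_{t\bmod2},\qquad l_t\in L_{t\bmod2}\qquad(t\ge0).$$

These points are the means of her randomised choices. If Min plans to stop at stage $t$, the expectation of $z$ is

$$F_t=\tfrac12\,j+\sum_{s<t}2^{-s-2}\,l_s+2^{-t-1}k_t.$$

If Min never stops, it is $\lim_t F_t$. Every strategy of Min is a mixture of these plans. So Max's strategy wins exactly when every $F_t$ is zero. Taking differences, this means

$$j=-k_0,\qquad l_t=2k_t-k_{t+1}\quad\text{for all }t. \tag{5}$$

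*Decoding.* Write $k_t=(2y_t,y_t')$ for even $t$ and $k_t=(y_t',2y_t)$ for odd $t$, where $(y_t,y_t')\in R$. Then $-k_0\in J$ exactly when $y_0\in Y$. For even $t$,

$$2k_t-k_{t+1}=(4y_t-y_{t+1}',\ \ 2y_t'-2y_{t+1}).$$

The first block always lies in $[-4,4]^d$. So this vector lies in $L_0$ exactly when $y_t'=y_{t+1}$. For odd $t$ the blocks are exchanged, and membership in $L_1$ gives the same condition.

Thus (5) is solvable exactly when $(Y,R)$ is viable. The number $4d$ of targets does not depend on $N$, and (3) completes the proof. ∎

## 6. Linear-constraint loops

**Proof of Theorem 5.** Keep $B$, $\gamma$ and $A=B/\gamma$ from Section 2. The loop has vector variables $X,\Lambda$ and scalar variables $\rho,\beta,z$. Its constraints are

$$
\begin{gathered}
z'=z,\qquad X'\ge BX,\qquad X'\ge0,\\
0\le\Lambda\le2ze,\qquad \Lambda\le ze+A^{\mathsf T}\Lambda',\\
\rho'=\gamma\rho-e\cdot X'\ge0,\qquad \beta'=\beta-e\cdot X'\ge0.
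\end{gathered}
$$

For input $N$, the initial polyhedron is

$$z\ge1,\qquad X=z\xi_0,\qquad \rho=\Lambda\cdot A\xi_0.$$

Suppose there is an infinite real run from this polyhedron. Then

$$x_t=\frac{X_t}{z\gamma^t},\qquad \lambda_t=\frac{\Lambda_t}{z},\qquad r_t=\frac{\rho_t}{z\gamma^t}$$

solve (C0)–(C3) with $x_0=\xi_0$. By Lemma 7(a), $X_t=z\xi_t$. The variable $\beta$ forces $\sum_t e\cdot X_t<\infty$. So the nonnegative integer vectors $\xi_t$ are eventually zero, and $N\in H$ by Lemma 6.

Conversely, suppose $N\in H$. Lemma 7(b) gives a rational solution with $x_0=\xi_0$ that is eventually zero. Reverse the substitution with $z=1$, and set $\beta_t=\sum_{s>t}e\cdot X_s$. This is an infinite rational run that takes only finitely many values. All constraints except $z\ge1$ are homogeneous. Multiplying by a common denominator therefore gives an infinite integer run from the initial polyhedron.

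So over each of $\mathbb Z$, $\mathbb Q$ and $\mathbb R$, the loop terminates from the initial polyhedron exactly when $N\notin H$.

For the last assertion, add a flag coordinate and take as transition relation the convex hull of

$$\{((0,1),(y,0)):y\in Y_N\}\ \cup\ \{((y,0),(y',0)):(y,y')\in R\}.$$

This is a computable rational polytope. In any of its points, the current flag equals the weight of the first set, and the next flag is zero. Hence the runs from $(0,1)$ consist of one step into $Y_N$ followed by a run of $R$. By (3), an infinite real run exists exactly when $N\notin H$. ∎

## 7. Remaining questions

The dimension $d$ comes from a universal counter machine and has not been optimised. In particular, we do not determine the least number of objectives for which achievability is undecidable. For stopping games it is at least three, by [5]. Theorem 5 uses the initial condition in an essential way, and does not address termination from all integer or all rational states.

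## References

1. S. Akshay, B. Genest, N. Vyas. Distribution-based objectives for Markov decision processes. LICS 2018.
2. P. Ashok, K. Chatterjee, J. Křetínský, M. Weininger, T. Winkler. Approximating values of generalized-reachability stochastic games. LICS 2020.
3. A. M. Ben-Amram, S. Genaim, A. N. Masud. On the termination of integer loops. *ACM TOPLAS* 34(4), 2012.
4. A. M. Ben-Amram, S. Genaim, J. Ouaknine, J. Worrell. Termination analysis of linear-constraint programs. arXiv:2509.06752.
5. R. Brenguier, V. Forejt. Decidability results for multi-objective stochastic games. ATVA 2016.
6. T. Chen, V. Forejt, M. Kwiatkowska, A. Simaitis, C. Wiltsche. On stochastic games with multiple objectives. MFCS 2013.
7. R. Cleaveland, M. Hennessy. Testing equivalence as a bisimulation equivalence. *Formal Aspects of Computing* 5, 1993.
8. Y. Deng, R. van Glabbeek, M. Hennessy, C. Morgan. Characterising testing preorders for finite probabilistic processes. *LMCS* 4(4:4), 2008.
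9. Y. Deng, R. van Glabbeek, M. Hennessy, C. Morgan. Testing finitary probabilistic processes. CONCUR 2009.
10. Y. Deng, C. Palamidessi. Axiomatizations for probabilistic finite-state behaviors. *Theoretical Computer Science* 373, 2007.
11. N. Fijalkow, S. Kiefer, M. Shirmohammadi. Trace refinement in labelled Markov decision processes. *LMCS* 16(2), 2020.
12. N. Fischer, R. van Glabbeek. Axiomatising infinitary probabilistic weak bisimilarity of finite-state behaviours. arXiv:1810.07488.
13. M. Graf, A. Lin, R. Majumdar. Solving qualitative multi-objective stochastic games. arXiv:2602.12927.
14. A. B. Hempel, P. J. Goulart, J. Lygeros. Every continuous piecewise affine function can be obtained by solving a parametric linear program. ECC 2013.
15. T. Karimov, J. Ouaknine, J. Worrell. Termination is decidable for linear constraint loops over the reals. arXiv:2612.11770.
16. N. Lynch, R. Segala, F. Vaandrager. Observing branching structure through probabilistic contexts. *SIAM Journal on Computing* 37(4), 2007.
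17. A. McIver, T. Rabehaja, G. Struth. Probabilistic concurrent Kleene algebra. arXiv:1306.2697.
18. M. Minsky. *Computation: Finite and Infinite Machines*. Prentice-Hall, 1967.
19. A. Paz. *Introduction to Probabilistic Automata*. Academic Press, 1971.
20. H. T. Siegelmann, E. D. Sontag. On the computational power of neural nets. *JCSS* 50(1), 1995.
21. Wang Yi, K. G. Larsen. Testing probabilistic and nondeterministic processes. PSTV 1992.
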